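# The scaling limit of minimizing curves in a Brownian potential: existence, uniqueness and universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the cutoff in the (1+1)-dimensional random-field interface problem of Otto, Palmieri and Wagner. After subtraction of a deterministic divergence, the minimal energy converges as a function of both endpoints, and the minimizers converge. The limit is a measurable function of the white noise and is characterized by four axioms. It is also the scaling limit of integer-valued interfaces with bounded i.i.d. disorder, at every temperature.

## 1. Introduction

Let $\xi$ be white noise on $\mathbb R^2$, with $\operatorname{Var}\xi(f)=\sigma^2\|f\|_2^2$ and $\sigma>0$. For a curve $\gamma:[s,t]\to\mathbb R$ put $\xi[\gamma]=\int_s^t\int_0^{\gamma(u)}\xi$. The problem

$$\text{minimize}\quad \tfrac12\int_s^t\dot\gamma^2-\xi[\gamma]$$

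models a domain wall of the planar random-field Ising model [DW, OPW]. It is scale invariant and ill posed, so it needs a cutoff. For $\sigma=1$ and mesh $1/N$ on $[0,1]$, the best known results are as follows.

- Otto, Palmieri and Wagner [OPW] proved that the minimum is $-(a^*+o(1))\log N$ with $a^*\in(0,\infty)$, and that the laws of the minimizers are tight.
- Dembin, Elboim and Peled [DEP], building on [DEHP], proved that the heights and the fluctuations of the minimum are of order one, with sharp tail exponents.
- Otto and Palmieri [OP] proved that, with a polygonal cutoff, the minimum is $-a^*\log N+O(1)$. The constant $a^*$ also governs the white-noise isoperimetric problem [COP].

Otto and Palmieri [OP, §1.3] raise the problem of constructing a renormalized limit analogous to the directed landscape [DOV], noting that no integrable structure is in sight. To my knowledge, convergence was not known for any cutoff. We prove it, and show that the limit is universal.

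### Models

Write $p=(s,x)$, $q=(t,y)$, $\mathbb D=\{(p,q):s<t\}$ and $Q(p,q)=\frac{(y-x)^2}{2(t-s)}$. For integer times and heights $h_s,\dots,h_t$ let

$$H(h)=\sum_{k=s+1}^t\Big(\tfrac12(h_k-h_{k-1})^2-W_k(h_{k-1},h_k)\Big).$$

- **Model I** [OPW]. Heights are real and $W_k(x,y)=\int_{k-1}^k\int_0^y\xi$.
- **Model II** [OP]. Heights are real and $W_k(x,y)=\xi[\ell]$, where $\ell$ is the segment from $(k-1,x)$ to $(k,y)$.
- **Model III.** Heights are integers and $W_k(x,y)=\int_0^y\zeta(k,\lceil z\rceil)\,dz+\omega(k,y)$. The pairs $(\zeta,\omega)(k,j)$ are bounded and i.i.d., with $\mathbb E\zeta=0$ and $\mathbb E\zeta^2=\sigma^2$. Thus $\zeta$ is a random field and $\omega$ is random-bond disorder.

Let $F(p,q)$ be the minimum of $H$ over paths from $p$ to $q$. In Model III we also allow $F=-\beta^{-1}\log\sum_he^{-\beta H(h)}$ for any fixed $\beta>0$. Put

$$\mu(N)=\frac{\mathbb EF(0,0;N,0)}N,\qquad F_N(p,q)=\frac{F(Np,Nq)}N-\mu(N)(t-s).$$

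In convergence statements, grid functions are interpolated multilinearly.

Let $\xi_r(E)=\xi(rE)/r$, which is again white noise. In Models I and II we build $F_N$ from $\xi_{1/N}$, so that $F_N$ is the problem with mesh $1/N$ in the fixed noise $\Xi_N=\xi$. In Model III the rescaled noise is $\Xi_N(t,x)=N\zeta(\lceil Nt\rceil,\lceil Nx\rceil)$.

### Results

**Theorem 1.** For each $\sigma$ there is a measurable map $\xi\mapsto\mathcal A(\xi)\in C(\mathbb D)$ with the following properties.

1. In Models I and II, $F_N\to\mathcal A(\xi)$ locally uniformly in probability. In Model III, $(F_N,\Xi_N)\to(\mathcal A(\xi),\xi)$ in law.
2. For fixed $p,q$, almost surely $\mathcal A$ has a unique geodesic from $p$ to $q$. Rescaled minimizers or Gibbs samples whose endpoints tend to $p,q$ converge uniformly to it, jointly with (1) and in the same sense.
3. Let $a=\sigma^{4/3}a^*$. In all models $\mu(N)/\log N\to-a$. For $0<r\le1$, almost surely
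$$\mathcal A(\xi)(rp,rq)=r\mathcal A(\xi_r)(p,q)+a\,r\log(1/r)\,(t-s).$$
4. In Model II, $\mu(N)+a\log N$ has a finite limit. Hence the $O(1)$ term in [OP] converges in law.

Geodesics are defined in §2. Theorem 1 follows from a characterization of the limit. For a time interval $I$ put

$$\|A\|_I=\sup_{s<t\text{ in }I;\ x,y}\frac{|A(p,q)-Q(p,q)|}{(t-s)^{1/3}(1+|x|+|y|)^{2/3}},\qquad\|A\|=\|A\|_{[0,1]}.$$

For grid functions the supremum is over the grid. For a shear $\theta(t,x)=(t+t_0,x+x_0+vt)$ define $\xi^\theta(E)=\xi(\theta E)$ and

$$(A^\theta-Q)(p,q)=(A-Q)(\theta p,\theta q)+\xi[\ell],$$

where $\ell$ is the segment from $\theta(s,0)$ to $\theta(t,0)$. This is how the formal energy transforms in a moving frame.

A **landscape** is a random $A\in C(\mathbb D)$, coupled with $\xi$, such that:

- **(L1)** $A(p,q)=\min_z[A(p,(u,z))+A((u,z),q)]$ for all $s<u<t$.
- **(L2)** The restrictions of $(A,\xi)$ to time intervals with disjoint interiors are independent.
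- **(L3)** $(A^\theta,\xi^\theta)$ has the law of $(A,\xi)$ whenever $v\in\mathbb Z$.
- **(L4)** For $0<r\le1$ the means $\kappa_r=\mathbb EA(0,0;r,0)/r$ exist, and $A_r(p,q)=A(rp,rq)/r-\kappa_r(t-s)$ satisfies $\sup_{r\le1}\mathbb Ee^{\lambda\|A_r\|}<\infty$ for all $\lambda$.

**Theorem 2.** $\mathcal A(\xi)$ is a landscape. Every landscape equals $\mathcal A(\xi)+d\,(t-s)$ almost surely, for a deterministic constant $d$.

Neither scale invariance nor measurability with respect to $\xi$ is assumed.

### Method

Given two landscapes $A,B$, measure the $B$-length of an $A$-geodesic at resolution $r$. It increases as $r$ is halved but stays bounded in mean, so the gain per scale tends to zero. If $A$ and $B$ disagreed about geodesics at scale $r$, we could steer the geodesic into the disagreements and bound this gain from below. Hence small-scale limits of $A$ and $B$ share optimal midpoints. A rigidity argument shows that these limits are equal, and the equality sums back to scale one. The argument gives no rate of convergence.

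Comparing subsequential limits by steering geodesics with Cameron–Martin shifts is an idea of Gwynne and Miller [GM]; see also [BK]. Step 1 of §3 adapts [DEHP, OPW]. For Model II, bounds uniform in the boundary heights appear in [OP]. Lemma 6 is an entropy version of the counting argument in [OPW].

Below, $c,C$ are positive constants that may depend on the model or landscape, but not on the scale.

## 2. Deterministic facts

Let $A$ be defined on $\mathbb D$ or on a grid, and satisfy the triangle inequality. The *excess* of a time-ordered chain $p=o_0,\dots,o_k=q$ is

$$e_A(o_0,\dots,o_k)=\sum_iA(o_{i-1},o_i)-A(p,q)\ge0.$$

Passing to a subchain does not increase the excess. The length $A(\gamma)$ of a continuous path is the supremum of these sums over chains on its graph. Its excess is $A(\gamma)-A(p,q)$, and a *geodesic* is a path of excess zero. In Model II only polygonal paths and grid times are used.

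Shears preserve excess, because $A^\theta(p,q)-A(\theta p,\theta q)$ has the form $\chi(q)-\chi(p)$.

A *potential* $\Phi$ is a finite sum of functions $1_I(u)\varphi(u,x)$, with $I$ an interval and $\varphi\in C_c^\infty(\mathbb R^2)$. Put

$$A^\Phi(p,q)=\inf_{\gamma:p\to q}\Big\{A(\gamma)-\int_s^t[\Phi(u,\gamma(u))-\Phi(u,0)]\,du\Big\}.$$

**Lemma 3.**

(a) Suppose $s,t\in I$ and $|I|,\|A\|_I,|x|,|y|,(t-s)^{-1}\le Y$. There is $C=C(Y)$ such that $e_A(p,(u,z),q)\ge z^2/C-C$, and every chain or path from $p$ to $q$ of excess at most $Y$ is $\frac12$-Hölder with constant $C$.

(b) If $A$ is continuous, satisfies (L1) and has $\|A\|_I<\infty$, then geodesics within $I$ exist and can be chosen measurably.

(c) Let $A_n$ be defined on $\mathbb D$ or on grids of vanishing mesh. Suppose $\limsup_n\|A_n\|_I<\infty$ for all bounded $I$, and $\inf_ze_{A_n}(p,(u,z),q)\to0$ uniformly in $u$ and locally uniformly in $(p,q)$. Then $A_n$ is asymptotically equicontinuous on compact sets, and every limit $A$ satisfies (L1).

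(d) In (c), suppose $A_n\to A$, and that each $A_n$ either comes from Model II or is continuous and satisfies (L1). Then $A_n^\Phi\to A^\Phi$ locally uniformly.

*Proof.* (a) Consider a chain $p,o,o',q$, and let $Z$ be the largest absolute height of $o,o'$. Its excess is at least

$$Q(p,o)+Q(o,o')+Q(o',q)-C(1+Z)^{2/3}.$$

The sum of the $Q$'s is at least $Z^2/C-C$. Bounded excess therefore bounds $Z$, and then each $Q$. Three-point chains are treated in the same way.

(b) Repeatedly insert leftmost minimizing midpoints. The resulting chains have excess zero, so by (a) they extend to a continuous path. It is a geodesic by continuity of $A$.

(c) Choose an almost optimal point $o$ for $(p,q)$ at a time close to $t-\delta$. It is bounded by (a). For $q'$ near $q$,

$$A_n(p,q')-A_n(p,q)\le Q(o,q')-Q(o,q)+C\delta^{1/3}+o(1).$$

Exchanging $q,q'$ and arguing likewise at $p$ gives equicontinuity. Since almost optimal points are bounded, (L1) holds in the limit.

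(d) Let the endpoints converge. Almost minimizers for $A_n^\Phi$ have bounded excess, so by (a) they converge along a subsequence to a path $\gamma$. Testing with fixed partitions bounds $A(\gamma)$ by the lower limit of their lengths. Thus $\liminf A_n^\Phi\ge A^\Phi$.

Conversely, take $\gamma$ of finite length and a partition of mesh $\delta$. Join the corresponding points of $\gamma$, or nearby grid points, by $A_n$-geodesics. The resulting paths have length at most $A(\gamma)+o(1)$. By (a) they are eventually within $C\sqrt\delta$ of $\gamma$, with $C$ independent of $\delta$. Let $n\to\infty$ and then $\delta\to0$. ∎

## 3. The a priori bound

**Proposition 4.** In all three models, $\mathbb P(\|F_N\|>u)\le Ce^{-cu^{3/2}}$ for all $N$ and $u\ge0$.

*Proof.* We first treat Models I and II and an auxiliary Model IV. The latter has real heights and

$$W_k(x,y)=\int_{\upsilon_k}^{\upsilon_k+y}\zeta(k,\lceil z\rceil)\,dz,$$

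with independent uniform $\upsilon_k\in[0,1]$. In these three models the $W_k$ are i.i.d., centered, and have stationary increments on $\mathbb R^2$. Write $W(h)=\sum_kW_k(h_{k-1},h_k)$, $m(n)=n\mu(n)$, and

$$U(p,q)=F(p,q)-Q(p,q)-m(t-s).$$

We use two concentration inequalities [Le]. An $L$-Lipschitz function of white noise has centered sub-Gaussian norm $\|\cdot\|_{\psi_2}\le CL$. By Talagrand's inequality, so does a convex or concave $L$-Lipschitz function of independent, uniformly bounded variables.

**Step 1: pointwise bounds.** Let $h^*$ minimize $H(h)-(h_n-h_0)^2/(2n)$ subject to $(h_0,h_n)\in S$, where $S=\{(0,0)\}$ or $S=[-n,n]^2$. We claim

$$\mathbb P(|h_k^*|>un)\le Ce^{-cu^3},\qquad\mathbb P(|U(0,0;n,0)|>un)\le Ce^{-cu^{3/2}}.\tag{1}$$

Let $|h|$ be the average of $|h_k|/n$ over $0\le k\le n$. Let $V_u$ be the minimum under the extra constraint $|h|\le u$. It is concave and $Cn\sqrt u$-Lipschitz in the noise, so

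$$\|V_u-\mathbb EV_u\|_{\psi_2}\le Cn\sqrt u\qquad(u\ge1).$$

In Model IV we apply this conditionally on the $\upsilon_k$, which change $H$ by at most $Cn$.

Fix $k$ and $\lambda=\pm u/2$, and let $\phi_j=\lambda\min\{j(n-k),k(n-j)\}/n$. Then $|\phi|\le u/8$, $\frac12\sum(\nabla\phi)^2\le\lambda^2n/8$, and $\sum\nabla h\nabla\phi=\lambda(h_k-\bar h_k)$, where $\bar h$ is the chord of $h$.

The environment $W(\cdot+\phi)-W(\phi)$ has the law of $W$. Let $\tilde V_u$ be its constrained minimum. On $\{|h^*|\le u/2\}$, the competitor $h^*-\phi$ gives

$$\lambda(h_k^*-\bar h_k^*)\le V_u-\tilde V_u+W(\phi)+\lambda^2n/8.$$

Using both signs of $\lambda$, we obtain on this event

$$|h_k^*|/n\le1+u/16+Z_k,\qquad\|Z_k\|_{\psi_2}\le Cu^{-1/2}.\tag{2}$$

Averaging over $k$ gives $\mathbb P(u/4<|h^*|\le u/2)\le Ce^{-cu^3}$. Summing dyadically gives $\mathbb P(|h^*|>u)\le Ce^{-cu^3}$. Now (2) yields the first bound in (1).

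For $S=\{(0,0)\}$, it follows that $|F(0,0;n,0)-\mathbb EV_u|\le u^2n$ outside probability $Ce^{-cu^3}$. So two independent copies of $F(0,0;n,0)$ differ by more than $2u^2n$ with probability at most $Ce^{-cu^3}$. Jensen's inequality gives the second bound.

**Step 2: uniformity in the heights.** Put $M_n=n^{-1}\sup_{|x|,|y|\le n}|U(0,x;n,y)|$. For $\Lambda\ge l$, cover $[-\Lambda,\Lambda]^2$ by squares of side $2l$. By stationarity of increments, on each square $U(0,\cdot\,;l,\cdot)$ is a copy of its restriction to $[-l,l]^2$, minus $W$ of a fixed line. Hence

$$\mathbb P\Big(\sup_{|x|,|y|\le\Lambda}|U(0,x;l,y)|>w\Big)\le C\frac{\Lambda^2}{l^2}\Big[\mathbb P\Big(M_l>\frac w{2l}\Big)+e^{-cw^2/(l\Lambda)}\Big].\tag{3}$$

Let $1\le l\le n/2$, $u\ge1$ and $\Lambda=\sqrt u\,n$. Outside probability $Ce^{-cu^{3/2}}$, both minimizers from Step 1 lie in $[-\Lambda,\Lambda]$ at times $l$ and $n-l$.

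Reroute the first and last $l$ steps of the pinned minimizer to endpoints $x,y$. This bounds $U(0,x;n,y)$ from above. Reroute those of the free minimizer to $0,0$. This bounds $\min_{|x|,|y|\le n}U(0,x;n,y)$ from below. Together,

$$nM_n\le|U(0,0;n,0)|+Cn\Lambda/l+2\sup|U(0,\cdot\,;l,\cdot)|+2\sup|U(n-l,\cdot\,;n,\cdot)|,$$

with suprema over $[-\Lambda,\Lambda]^2$. By (1) and (3), for $u\ge C_1(n/l)^2$,

$$\mathbb P(M_n>u)\le C_1e^{-c_1u^{3/2}}+C_1u^2\,\mathbb P(M_l>c_1un/l).\tag{4}$$

Fix an integer $n_0\ge\max(2,2/c_1)$ and a large $u_0$. We show that $\mathbb P(M_n>u)\le2C_1e^{-c_1u^{3/2}}$ for all $n$ and $u\ge u_0$.

The variable $M_1=\sup_{[-1,1]^2}|W_1|$ has Gaussian tails. So (4) with $l=1$ handles $n<n_0$. For $n\ge n_0$ take $l=\lfloor n/n_0\rfloor$. The last term of (4) is then at most $C_1u^2\mathbb P(M_l>2u)$, and induction on $n$ closes.

For $l\le4N$, sum (3) over $\Lambda=2^jN$, $j\ge2$, with $w=cul^{1/3}\Lambda^{2/3}$. For $u\ge1$ this gives

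$$\mathbb P\Big(\sup_{x,y}\frac{|U(0,x;l,y)|}{l^{1/3}(N+|x|+|y|)^{2/3}}>u\Big)\le Ce^{-cu^{3/2}(N/l)^{1/3}}.\tag{5}$$

**Step 3: uniformity in time.** Split the pinned minimizer of duration $n+n'$ at time $n$. By (1), (5) and the triangle inequality,

$$0\le m(n)+m(n')-m(n+n')\le C(n+n').$$

Thus $|\mu(2^j)-\mu(2^k)|\le C|j-k|$. For $2^{k-1}<n\le2^k$, adding the binary digits of $n$ in increasing order gives

$$|m(n)-n\mu(2^k)|\le C\sum_{j\le k}2^j(1+k-j)\le Cn.$$

Hence $|m(l)-l\mu(N)|\le Cl(1+|\log(N/l)|)\le Cl^{1/3}N^{2/3}$ for $l\le4N$.

Put $T(p,q)=F(p,q)-Q(p,q)-\mu(N)(t-s)$. By (5) and a union bound, outside probability $Ce^{-cu^{3/2}}$,

$$|T(p,q)|\le Cu\,(t-s)^{1/3}(N+|x|+|y|)^{2/3}\tag{6}$$

holds for all $x,y$ on all *special* intervals. These are the subintervals of $[0,5N]$ of length at most $4N$ having the form $[i2^j,(i+1)2^j]$ or $[i2^j,(i+2)2^j]$.

The function $T$ is subadditive along straight lines. Every integer interval is a union of dyadic intervals, at most two of each length. This gives the upper bound on $T$ in (6) for every integer subinterval of $[0,5N]$ of length at most $4N$.

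For the lower bound on $[s,t]\subset[0,N]$, extend the segment $pq$ to a segment $p'q'$ over a special interval of length at most $4(t-s)$. Then use

$$T(p,q)\ge T(p',q')-T(p',p)-T(q,q'),$$

omitting terms of zero duration. This proves the proposition for Models I, II and IV.

**Step 4: Model III.** It suffices to show that $|F^{\rm III}-F^{\rm IV}|\le Cn$ for integer endpoints at time distance $n$. Let $H^0$ be the Hamiltonian of Model IV with all $\upsilon_k=0$. Both Hamiltonians are within $Cn$ of $H^0$.

Round the heights of a real path independently to neighboring integers, preserving their means. This preserves the expected potential in $H^0$ and raises the expected elastic energy by at most $n/4$. So the integer and real minima of $H^0$ differ by at most $n/4$. This settles zero temperature and bounds the free energy from above.

For the lower bound let $D_k=h_{k+1}-2h_k+h_{k-1}$. Replacing $h_k$ by the mean of its neighbors lowers $H^0$ by at least $D_k^2/4-C|D_k|$. Do this at all even interior sites, or at all odd ones, and average the two inequalities:

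$$H^0(h)\ge\min H^0+\sum_k\big(D_k^2/8-C|D_k|\big).$$

An integer path is determined by its endpoints and the integers $D_k$. Hence $\sum_he^{-\beta H^0(h)}\le C^ne^{-\beta\min H^0}$. ∎

## 4. Subsequential limits

For a potential $\Phi$ put

$$\rho_\Phi=\exp\big(-\sigma^{-2}\big[\xi(\partial_x\Phi)+\tfrac12\|\partial_x\Phi\|_2^2\big]\big).$$

We will use the following additional property of a landscape.

- **(CM)** For every $\Phi$, the law of $A^\Phi$ under $\rho_\Phi\mathbb P$ is the law of $A$ under $\mathbb P$.

Call $(A,B,\xi)$ a **pair** if $A$ and $B$ are landscapes, (L2) and (L3) hold jointly for the triple, and $A$ satisfies (CM).

We identify a noise with its coefficient sequence in an orthonormal basis of $L^2$. Since $\operatorname{Var}\Xi_N(f)\le\sigma^2\|f\|_2^2$, joint convergence of the coefficients extends to $\Xi_N(f_N)$ whenever $f_N\to f$ in $L^2$.

**Lemma 5.**

(a) In each model, $(F_N,\Xi_N)$ is tight, and every limit is a landscape with $\kappa_1=0$. Limits of Model II also satisfy (CM), and satisfy (L3) for all real $v$.

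(b) If $(A,B,\xi)$ is a pair, then $(A_r,B_r,\xi_r)$ is tight as $r\to0$. Every limit is a pair with $\kappa_1^A=\kappa_1^B=0$.

*Proof.* Rescaling gives, for $T\ge1$,

$$\|A_r\|_{[0,T]}\le C_T\big(\|A_{rT}\|+\mathbb E\|A_{rT}\|\big).$$

The same inequality compares $F_N$ with a copy of $F_{TN}$ for integer $T$. With time stationarity, it controls the norms on every bounded interval.

The remaining hypotheses of Lemma 3(c) need checking only at positive temperature. There the Gibbs probability of visiting $o$ is $\exp(-\beta Ne_{F_N}(p,o,q))$, which gives the triangle inequality. By Lemma 3(a), when the norm is bounded and $0<\delta<1$,

$$\text{Gibbs probability of visiting some }o\text{ with }e_{F_N}(p,o,q)>\delta\ \le\ CN^2e^{-\beta N\delta}.\tag{7}$$

So for large $N$ every grid time has a point of excess at most $\delta$.

Lemma 3(c) now gives tightness and (L1). We use Skorokhod's representation, including the norms among the variables. In Model III, $\Xi_N$ converges to white noise by Lindeberg's theorem.

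Independence passes to the limit for separated intervals, and then by continuity to adjacent ones. This gives (L2).

Each discrete model is invariant under grid translations and integer shears. In Models I and III the line in the definition of $(A^\theta,\xi^\theta)$ is replaced by a step function, and the resulting error vanishes in $L^2$. In Model II the invariance is exact for all real $v$. This gives (L3).

Means converge by uniform integrability. Also $(F_N)_r$ has the law of $F_{rN}$ when $rN$ is an integer, and $(A_r)_{r'}=A_{rr'}$. Thus (L4) follows from lower semicontinuity of the norm and Fatou's lemma.

Finally, in Model II we have $F_N(\xi+\partial_x\Phi)=F_N^\Phi(\xi)$, so (CM) for $F_N$ is the Cameron–Martin theorem. Property (CM) is preserved by rescaling. It passes to limits by Lemma 3(d), because the densities converge and have a fixed integrable law. ∎

## 5. Uniqueness

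Fix a pair $(A,B,\xi)$. We prove that $B-A=d\,(t-s)$. Throughout this section, scales $r,R\le1$ are powers of two.

### 5.1 A geodesic has bounded entropy per step

A *box* at scale $r$ is a triple $b=(i,k,k')\in\mathbb Z^3$. Its frame is the map $r\theta_b$, where

$$\theta_b(t,x)=(i+t,\ x+k+(k'-k)t).$$

Write $(A^b,B^b,\xi^b)$ for $(A_r,B_r,\xi_r)$ transformed by $\theta_b$. It has the law of $(A_r,B_r,\xi_r)$. Its restriction to $[0,1]$ depends only on the time strip $[ir,(i+1)r]$.

Let $\gamma$ be a geodesic of $A$ or of $B$ between deterministic points at times $0$ and $1$. Put $\Gamma_i=\lfloor\gamma(ir)/r\rfloor$ and $b_i=(i,\Gamma_i,\Gamma_{i+1})$ for $0\le i<1/r$. In the frame of $b_i$, the heights of $\gamma$ at times $0$ and $1$ lie in $[0,1]$.

**Lemma 6.** There is $C_0$, independent of $r$, with the following property. Let $X\ge0$ be a function of the triple restricted to $[0,1]$, and put $X_b=X(A^b,B^b,\xi^b)$. Then

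$$\mathbb E\Big[r\sum_iX_{b_i}\Big]\le C_0+\log\mathbb Ee^{X(A_r,B_r,\xi_r)}.$$

*Proof.* Let $\pi$ be the probability mass function of the sequence $\Gamma$, and let $\mathcal H(r)$ be $r$ times its Shannon entropy. By Jensen's inequality,

$$\mathbb E\Big[\sum_iX_{b_i}+\log\pi(\Gamma)\Big]\le\log\sum_g\pi(g)\,\mathbb Ee^{\sum_iX_{b_i(g)}}.$$

For a fixed sequence $g$, the terms $X_{b_i(g)}$ are i.i.d. This proves the lemma with $\mathcal H(r)$ in place of $C_0$.

It remains to bound $\mathcal H$. We have $\mathcal H(1)=0$. The sequence at scale $r/2$ is determined by $\Gamma$, one bit per old time, and the integers $n_i=\lfloor2z_i\rfloor$, where $z_i$ is the midpoint height in the frame of $b_i$.

This midpoint has zero excess, so $|n_i|\le C(1+\|A^{b_i}\|+\|B^{b_i}\|)$. By (L4) and the inequality just proved,

$$r\sum_i\mathbb E|n_i|\le C(1+\mathcal H(r)).$$

An integer variable $n$ has entropy at most $C+\log(1+\mathbb E|n|)$. Subadditivity of entropy and concavity of the logarithm give

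$$\mathcal H(r/2)\le\tfrac12\mathcal H(r)+C+\log(1+\mathcal H(r)).$$

Hence $\mathcal H$ is bounded. ∎

### 5.2 The gain per scale vanishes

Let $\gamma$ be an $A$-geodesic from $P=(0,x)$ to $P'=(1,y)$. Put

$$S_r=\sum_iB\big(ir,\gamma(ir);(i+1)r,\gamma((i+1)r)\big),$$

$$d_r=\kappa_r^B-\kappa_r^A,\qquad X(r)=\sup_{z,z'\in[0,1]}|(B_r-A_r)(0,z;1,z')|.$$

Let $X_b$ be the copy of $X(r)$ in box $b$. Since $A$ is additive along $\gamma$,

$$B(P,P')\le S_r\le A(P,P')+d_r+r\sum_iX_{b_i}.$$

A $B$-geodesic gives the corresponding inequality with $A$ and $B$ exchanged. By Lemma 6, for every $\lambda>0$,

$$\mathbb E|B(P,P')-A(P,P')-d_r|\le\frac2\lambda\Big(C_0+\log\mathbb Ee^{\lambda X(r)}\Big).\tag{8}$$

Taking $\lambda=1$ and using (L4), we see that $d_r$, and hence $\mathbb ES_r$, is bounded. The triangle inequality gives $S_{r/2}\ge S_r$. Therefore

$$\mathbb E(S_{r/2}-S_r)\to0\qquad(r\to0).\tag{9}$$

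### 5.3 Steering the geodesic

Define

$$J_{A,B}(x,y)=\min_z\,(e_A+e_B)\big((0,x),(\tfrac12,z),(1,y)\big).$$

It is continuous, and it vanishes exactly when $A$ and $B$ have a common optimal midpoint.

**Lemma 7.** Fix $v\in\mathbb R$ and $\varepsilon>0$. Let $G(r)$ be the event that $J_{A_r,B_r}(x,y)\ge\varepsilon$ whenever $|x|\le\varepsilon$ and $|y-v|\le\varepsilon$. Then $\mathbb P(G(r))\to0$ as $r\to0$.

*Proof.* Otherwise, after decreasing $\varepsilon$, we have $\mathbb P(G(r))\ge\varepsilon$ along a sequence $r\to0$. We will contradict (9) for the geodesic $\gamma$ from $P=(0,0)$ to $P'=(1,0)$.

Let $\lambda=2(C_0+\log2)$ and $\delta=e^{-\lambda}$. Fix a power of two $K\ge4$ with $(1-\varepsilon)^{K-2}\le\delta/3$. We use boxes at scale $R=Kr$. Fix $Y$ such that $\mathbb P(\|A_R\|>Y)\le\delta/3$ for all $R\le1$. Put $w=\varepsilon/K$.

Work in the frame of a box $b=(i,k,k')$ with $0\le i<1/R$. For $1\le j\le K-2$ put $s=j/K$ and $t=(j+1)/K$. Call $(s,0)$ and $(t,v/K)$ the *targets*. Define two events.

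- $G_{b,j}$ is the copy of $G(r)$ in the strip $[s,t]$. It says that, for endpoints at times $s,t$ within $w$ of the targets, every midpoint has $e_{A^b}+e_{B^b}\ge w$.
- $E_{b,j}$ is the event that, at each of the times $s,t$, all minimizers $o$ of $A(P,o)+A(o,P')$ lie within $w$ of the target.

For fixed $b$, the events $G_{b,j}$ are independent and have probability at least $\varepsilon$.

**Step 1: a potential that forces $E_{b,j}$.** Take a smooth $0\le\varphi\le1$, equal to $1$ on $[-w/4,w/4]$ and supported in $[-w/2,w/2]$. Let $\Phi_{b,j}$ be the potential which in the frame of $b$ equals

$$M\big[1_{[s-\tau,s]}(u)\varphi(x)+1_{[t,t+\tau]}(u)\varphi(x-v/K)\big].$$

We claim that $\tau<1/K$ and $M$ can be chosen, depending only on $K,Y,v,\varepsilon$, so that

$$b_i=b\ \text{ and }\ \|A^b\|\le Y\quad\Longrightarrow\quad E_{b,j}\text{ holds for }A^{\Phi_{b,j}}.\tag{10}$$

Measure all lengths in the frame. Replace $\gamma$ on $[0,1]$ by three geodesics passing through the targets. The new path has excess at most $C_2=C_2(K,Y,v)$. By Lemma 3(a), for small $\tau$ it stays within $w/4$ of the target height in each of the two windows. It therefore collects the maximal reward $2M\tau$.

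A minimizing point for $A^{\Phi_{b,j}}$ lies on a path $\gamma'$ from $P$ to $P'$ whose perturbed length is within $1$ of the infimum. Comparison with the preceding path gives

$$\operatorname{excess}(\gamma')+\Big(2M\tau-\int\Phi_{b,j}(u,\gamma'(u))\,du\Big)\le C_2+1.$$

Both terms are nonnegative. Choose $M=(C_2+2)/\tau$. Then $\gamma'$ meets the support of the potential in both windows.

The subpath between these two visits has bounded endpoints, duration at least $1/K$, and excess at most $C_2+1$. Its Hölder constant from Lemma 3(a) does not depend on $\tau$. For small $\tau$, it is therefore within $w$ of the targets at times $s,t$. This proves (10).

**Step 2: tame boxes.** The norm $\|\partial_x\Phi_{b,j}\|_2$ is unchanged by shears and dilations. So there is $c_2>0$, independent of $r$ and $b$, with

$$\mathbb P\big(\min_j\rho_{\Phi_{b,j}}<c_2\big)\le\delta/3.$$

Call $b$ *tame* if $\|A^b\|\le Y$, all these densities are at least $c_2$, and some $G_{b,j}$ holds. A box fails to be tame with probability at most $\delta$. Lemma 6 with $X=\lambda1_{\text{not tame}}$ gives

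$$R\sum_i\mathbb P(b_i\text{ is tame})\ge\tfrac12.\tag{11}$$

**Step 3: change of measure.** Write $\Phi=\Phi_{b,j}$. It vanishes inside the strip $[s,t]$, so $A^\Phi=A$ there. The density $\rho_\Phi$ and the restrictions of $A^\Phi$ before and after the strip depend only on data outside it.

By (L2) and (CM), under $\rho_\Phi\mathbb P$ the pair $(A^\Phi,1_{G_{b,j}})$ therefore has the original law of $(A,1_{G_{b,j}})$. With (10), this gives

$$\mathbb P(E_{b,j}\cap G_{b,j})\ge c_2\,\mathbb P(b_i=b,\ b\text{ tame},\ G_{b,j}).\tag{12}$$

The difference $S_{r/2}-S_r$ is the sum of the $B$-excesses of the midpoints of $\gamma$ over all strips of length $r$. On $E_{b,j}\cap G_{b,j}$, the strip indexed by $(i,j)$ contributes at least $wR$, because the corresponding $A$-excess is zero.

For fixed $(i,j)$, the event $E_{b,j}$ can hold for at most $C(K,v,\varepsilon)$ boxes simultaneously. Indeed, it confines the axis of the box near $\gamma$ at two times $1/K$ apart. Summing (12) over $b,j$ and using (11),

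$$\mathbb E(S_{r/2}-S_r)\ge cwR\sum_i\mathbb P(b_i\text{ is tame})\ge cw/2.$$

This contradicts (9). ∎

### 5.4 Optimal midpoints determine the energy

**Lemma 8.** If a pair has $J_{A,B}\equiv0$ almost surely, then almost surely $\Delta(x,z)=(B-A)(0,x;\frac12,z)$ does not depend on $(x,z)$.

*Proof.* Call the restrictions of $(A,B)$ to $[0,\frac12]$ and $[\frac12,1]$ the past and the future. They are independent. By Fubini, there is a full-measure set of pasts with finite norms, for each of which $J\equiv0$ for almost every future. Let $\mathcal F$ be the deterministic family of all

$$(f,\tilde f)=\big(A(0,x;\tfrac12,\cdot),\ B(0,x;\tfrac12,\cdot)\big)$$

arising from these pasts and from $x\in\mathbb R$. Put $g=A(\frac12,\cdot\,;1,0)$ and $\tilde g=B(\frac12,\cdot\,;1,0)$. For each $(f,\tilde f)\in\mathcal F$, almost surely $f+g$ and $\tilde f+\tilde g$ have a common minimizer. All four functions tend to $+\infty$ at infinity.

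**Step 1: the law of $g$ has large support.** Let $O$ be a Borel set of continuous functions, invariant under adding constants. Call $\psi$ *stable in $O$* if $\psi_n\in O$ eventually whenever $\psi_n-\psi$ is uniformly bounded and tends to zero locally uniformly. We claim:

> If almost surely there is $\varphi\in C_c(\mathbb R)$ such that $g-\varphi$ is stable in $O$, then $\mathbb P(g\in O)>0$.

For $\varphi'\in C_c^\infty(\mathbb R)$ let $g^{\varphi',\tau}=A^\Phi(\frac12,\cdot\,;1,0)$, where $\Phi=\tau^{-1}1_{[1/2,1/2+\tau]}(u)\varphi'(x)$. It differs from $g$ by at most $2\|\varphi'\|_\infty$. Its almost minimizing paths have bounded excess, uniformly in $\tau$. By Lemma 3(a), it tends locally uniformly to $g-\varphi'+\varphi'(0)$ as $\tau\to0$.

Take $\tau$ rational and $\varphi'$ in a countable set that is uniformly dense in $C_c$. Under the hypothesis, almost surely one of these countably many functions $g^{\varphi',\tau}$ lies in $O$. Some fixed one does so with positive probability, and (CM) proves the claim.

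The same argument applies to $A(0,0;\frac12,\cdot)$. In particular, for distinct $z,z',z''$,

$$\{(f(z)-f(z'),\,f(z')-f(z'')):(f,\tilde f)\in\mathcal F\}\ \text{ is dense in }\mathbb R^2.\tag{13}$$

**Step 2: monotonicity.** For any $(f_1,\tilde f_1),(f_2,\tilde f_2)\in\mathcal F$ and any $z_1,z_2$, we claim

$$f_1(z_1)-f_1(z_2)<f_2(z_1)-f_2(z_2)\ \Longrightarrow\ \tilde f_1(z_1)-\tilde f_1(z_2)\le\tilde f_2(z_1)-\tilde f_2(z_2).\tag{14}$$

Choose $k$ with $(f_1-f_2)(z_1)<k<(f_1-f_2)(z_2)$, and put $f_0=\min(f_1,f_2+k)$. Given $g$, there is $\varphi\in C_c$ such that $f_0+g-\varphi$ is minimized exactly at $z_1$ and $z_2$. Then $f_i+g-\varphi$ has the unique minimizer $z_i$, for $i=1,2$.

By Step 1, for any $\delta>0$, with positive probability all minimizers of $f_i+g$ lie within $\delta$ of $z_i$, for both $i$. Hence there is a future for which $\tilde f_i+\tilde g$ has a minimizer $z_i'$ within $\delta$ of $z_i$, for both $i$. Add the inequalities

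$$(\tilde f_1+\tilde g)(z_1')\le(\tilde f_1+\tilde g)(z_2'),\qquad(\tilde f_2+\tilde g)(z_2')\le(\tilde f_2+\tilde g)(z_1').$$

The unknown function $\tilde g$ cancels. Letting $\delta\to0$ gives (14).

**Step 3: linearity.** For $z\ne z'$ define

$$\Psi_{z,z'}(\alpha)=\sup\{\tilde f(z)-\tilde f(z'):(f,\tilde f)\in\mathcal F,\ f(z)-f(z')<\alpha\}.$$

By (13) and (14), this function is finite and nondecreasing. If $f(z)-f(z')=\alpha$, then

$$\Psi_{z,z'}(\alpha)\le\tilde f(z)-\tilde f(z')\le\Psi_{z,z'}(\alpha+).$$

Using (13) at continuity points, we obtain for almost every $(\alpha,\alpha')$

$$\Psi_{z,z'}(\alpha)+\Psi_{z',z''}(\alpha')=\Psi_{z,z''}(\alpha+\alpha').$$

Applying $\partial_\alpha\partial_{\alpha'}$ in the sense of distributions shows that every $\Psi_{z,z''}$ is affine.

Fix one past and let $x\to\infty$. The norm bounds show that both $f(z)-f(z')$ and $\tilde f(z)-\tilde f(z')$ equal $-2x(z-z')+O(x^{2/3})$. So each $\Psi$ has slope one.

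It follows that $\Delta(x,z)-\Delta(x,0)=\chi(z)$ for a deterministic continuous function $\chi$. By (L3), the law of $\Delta$ is invariant under simultaneous translation of $x$ and $z$, so $\chi$ is additive. It grows sublinearly, hence vanishes.

Thus $\Delta$ does not depend on $z$. Exchanging the roles of past and future shows that $(B-A)(\frac12,z;1,y)$ does not depend on $z$. By time stationarity, $\Delta$ does not depend on $x$ either. ∎

### 5.5 Conclusion

**Proposition 9.** Every pair satisfies $B-A=d\,(t-s)$ almost surely, for a deterministic $d$.

*Proof.* Let $(A',B',\xi')$ be a limit of $(A_r,B_r,\xi_r)$ along dyadic $r\to0$, as in Lemma 5(b). By Lemma 3(a), the functions $J$ converge locally uniformly.

Suppose $J_{A',B'}(0,v)>0$ with positive probability. By continuity, for some $\varepsilon>0$ it exceeds $\varepsilon$ on the square in Lemma 7 with positive probability. This contradicts that lemma. Translation invariance and continuity therefore give $J_{A',B'}\equiv0$. The same holds for every dyadic rescaling of $(A',B')$, since it is another such limit.

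By Lemma 8 and stationarity, on each dyadic interval $I\subsetneq[0,1]$ the difference $B'-A'$ is a random constant $\Delta_I$, not depending on the two heights. By (L1), the same holds on $[0,1]$, and

$$\Delta_{[0,1]}=\sum_{|I|=2^{-k}}\Delta_I.$$

The summands are independent, and by (L4) each has variance at most $C4^{-k}$. Letting $k\to\infty$ shows that $\Delta_{[0,1]}$ is deterministic. Its mean is zero, so it vanishes.

This holds for every subsequential limit, so $X(r)\to0$ in probability. By (L4), $\mathbb Ee^{\lambda X(r)}\to1$ for every $\lambda$. In (8), let $r\to0$ and then $\lambda\to\infty$. We find that $d_r$ converges to some $d$, and that $(B-A)(0,x;1,y)=d$ almost surely.

The same argument on any dyadic interval $I$ gives the value $d|I|$. Property (L1) and continuity finish the proof. ∎

## 6. Proofs of the theorems

**Proof of Theorem 2.** Let $(A,\xi)$ be a subsequential limit of Model II, and let $(B,\xi)$ be any landscape. Couple $A$ and $B$ to be conditionally independent given $\xi$. We check that this is a pair.

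Partition time into finitely many intervals. By (L2), given $\xi$ the restrictions of $A$ are independent, and each has a law depending only on the noise in its own interval. The same holds for $B$, which gives joint (L2). A shear preserves the two marginal laws and the conditional independence, which gives joint (L3).

By Proposition 9, $B=A+d\,(t-s)$. If $B$ is a conditionally independent copy of $A$, then $d=0$, so the conditional law of $A$ given $\xi$ is a point mass. This defines $\mathcal A(\xi)$ and proves the theorem. ∎

**Proof of Theorem 1.**

*(1)* By Lemma 5 and Theorem 2, every subsequential limit of $(F_N,\Xi_N)$ is $(\mathcal A(\xi),\xi)$. The constant $d$ is zero because $\kappa_1=0$.

In Models I and II the noise is fixed. Approximating $\mathcal A$ in probability by continuous functions of $\xi$ shows that $(F_N,\mathcal A(\xi))\to(\mathcal A(\xi),\mathcal A(\xi))$ in law. This is convergence in probability.

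*(2)* Fix $s<u<t$, and put $f=\mathcal A(p,(u,\cdot))$ and $g_y=\mathcal A((u,\cdot),(t,y))$. By invariance under real shears, the probability that $f+g_y$ has several minimizers does not depend on $y$.

By independence and a shear fixing the line at time $u$, the pair $(f,g_{y+v(t-u)})$ has the law of $(f,\ z\mapsto g_y(z)-vz)$, modulo additive constants. For fixed $f$ and $g_y$, the function $f(z)+g_y(z)-vz$ has a unique minimizer for all but countably many $v$. Integrating over $v$ shows that the probability of several minimizers is zero. Taking all rational $u$ proves uniqueness of the geodesic.

Along a discrete minimizer or Gibbs sample with endpoints $p_N,q_N$, we have $\max_oe_{F_N}(p_N,o,q_N)\to0$ in probability. This is immediate at zero temperature and follows from (7) otherwise. In a Skorokhod coupling, a limit of such points $o$ at an interior time has zero excess, so it lies on the geodesic. Lemma 3(a) bounds these points and handles times tending to $s$ or $t$. Hence the convergence is uniform.

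*(3)* The rescaled function $\mathcal A_r$ is a landscape for $\xi_r$ with $\kappa_1=0$, so it equals $\mathcal A(\xi_r)$. Consequently $\kappa_{rr'}=\kappa_r+\kappa_{r'}$. Since $\kappa$ is continuous, $\kappa_r=a\log(1/r)$ for some $a$.

By (1) and uniform integrability, in every model

$$\max_{N/2\le n\le N}\big|\mu(n)-\mu(N)-a\log(N/n)\big|\to0.\tag{15}$$

Hence $\mu(N)/\log N\to-a$. For $\sigma=1$, [OPW, Theorem 2] states that this limit in Model I, along powers of two, is $-a^*<0$. Multiplying heights by $\sigma^{2/3}$ gives $a=\sigma^{4/3}a^*$ in general.

*(4)* Put $\nu(n)=\mu(n)+a\log n$, and let $N=2^kl$. In Model II, $F_N$ is exactly covariant under shears of $\xi$ with grid time shifts. Lemma 6 and the derivation of (8) therefore apply to $(\mathcal A,F_N,\xi)$ at scales $r\ge2^{-k}$. By Proposition 4, $C_0$ is independent of $N$.

At $r=2^{-k}$ we have $d_r=\nu(l)-\nu(N)$, and $X(r)$ has the law of

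$$\sup_{x,y\in[0,1]}|(F_l-\mathcal A)(0,x;1,y)|.$$

As $l\to\infty$ this tends to zero in probability, with all exponential moments bounded. Use (8) with $P=(0,0)$ and $P'=(1,0)$, where both energies are centered. Letting $l\to\infty$ and then $\lambda\to\infty$ gives

$$\sup_k|\nu(2^kl)-\nu(l)|\to0.$$

Together with (15), this shows that $\nu$ is a Cauchy sequence. ∎
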